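\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ud}{\,\mathrm{d}}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[Bilinear triangular truncations and ergodic averages]{Bilinear triangular truncations and ergodic averages on non-commutative $L^p$ spaces}
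\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a bilinear version of Macaev's theorem on triangular truncation. Every bounded function of three variables that is monotone in each of them is a bilinear Schur multiplier on non-commutative $L^p$ spaces, for all H\"older triples of exponents in $(2,\infty)$. No smoothness, transversality or translation invariance is assumed, and the bound depends only on the exponents. It follows that arbitrary increasing curves and convex sets define bounded operator-valued bilinear Fourier multipliers. We also prove that the double ergodic averages of two commuting trace preserving automorphisms of a finite von Neumann algebra converge in norm and bilaterally almost uniformly. This answers a question of Austin, Eisner and Tao. Both theorems fail for trilinear operators.
\end{abstract}

\maketitle

\section{Introduction}

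Erasing the entries of a matrix on one side of a monotone staircase is a bounded operation on the Schatten class $S^p$, $1<p<\infty$. This is Macaev's theorem on triangular truncation \cite{GK}. It holds in the $L^p$ spaces of every semifinite von Neumann algebra, and by transference it is equivalent to the boundedness of the Hilbert transform on functions with values in these spaces, see \cite{PX}. Its statement involves nothing but the order of the rows and the columns.

The known multilinear results require much more of the symbol. Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV1} extended multilinear Calder\'on--Zygmund operators to H\"older tuples of non-commutative $L^p$ spaces. For Fourier multipliers, this covers symbols that are smooth away from one point. Potapov, Skripka and Sukochev \cite{PSS} had earlier bounded the Schur multipliers given by divided differences. Symbols that are singular along a line, like that of the bilinear Hilbert transform of Lacey and Thiele \cite{LT}, were treated in \cite{AU,DLMV2}. For Schatten classes those results need $\sum_j 1/\max(p_j,p_j')>1$, which no H\"older triple satisfies; see also \cite{CKV}.

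Rougher singularities are difficult already for scalar functions. Grafakos and Li \cite{GL} treated the disc, and Chen, Hsu and Lin \cite{CHL} treated Lipschitz curves that stay away from the three degenerate directions. Saari and Thiele \cite{ST} and Ciccone \cite{Ci} bounded certain special staircases, motivated by the question of whether every convex set is a bilinear multiplier.

There is a similar gap in ergodic theory. The linear ergodic theorems were extended to von Neumann algebras by Lance \cite{La}, Yeadon \cite{Ye} and Junge--Xu \cite{JX}. On a probability space, the double averages of two commuting transformations converge in norm by Conze--Lesigne \cite{CL}, and Bourgain \cite{Bo} proved almost everywhere convergence for two powers of one transformation. For a trace preserving automorphism $\alpha$ of a finite von Neumann algebra, Austin, Eisner and Tao \cite{AET} showed that the averages of $\tau(a\,\alpha^n(a)\,\alpha^{2n}(a))$ converge if $\alpha$ is ergodic, and that convergence can fail with four factors. They left open the case of three factors without ergodicity.

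In this article we prove the bilinear triangular truncation theorem with order as the only hypothesis, and we prove the bilinear ergodic theorem.

\subsection{Main results}
Let $\M$ be a von Neumann algebra with a normal, semifinite, faithful trace $\tau$, and let $\J_N=\{1,\dots,N\}$. A \emph{resolution} is a family $(e(x))_{x\in\J_N}$ of mutually orthogonal projections of $\M$. Three resolutions, which need not commute with each other, and a symbol $m$ on $\J_N^3$ define the form
\[
\Lambda_m(a_1,a_2,a_3)=\sum_{x\in\J_N^3} m(x)\,\tau\big(e_1(x_1)a_1e_2(x_2)a_2e_3(x_3)a_3\big).
\]
For matrices and coordinate projections, this is the form dual to the bilinear Schur multiplier $(a,b)\mapsto\big(\sum_y m(x,y,z)a_{xy}b_{yz}\big)_{x,z}$. We call a real function \emph{monotone} if, for each $j$, it is either everywhere non-decreasing or everywhere non-increasing in $x_j$. Our exponents satisfy
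\begin{equation}\label{e:range}
2<p_1,p_2,p_3<\infty,\qquad \tfrac1{p_1}+\tfrac1{p_2}+\tfrac1{p_3}=1.
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{e:range}. If $m$ is monotone, then
\begin{equation}\label{e:main}
|\Lambda_m(a_1,a_2,a_3)|\le C\|m\|_\infty\prod_{j=1}^3\|a_j\|_{L^{p_j}(\M)},
\end{equation}
where $C$ depends only on $p_1,p_2,p_3$.
\end{thm}

Thus one may keep the terms of a matrix product that lie under an arbitrary three-dimensional staircase. We make no claim outside the range \eqref{e:range}. For $D\subset\R^2$ write
\[
T_D(f_1,f_2)(s)=\int_D\widehat f_1(\xi_1)\widehat f_2(\xi_2)e^{2\pi i s(\xi_1+\xi_2)}\ud\xi .
\]

\begin{cor}\label{cor:fourier}
Assume \eqref{e:range}. The following hold with constants depending only on the exponents.
\begin{enumerate}
\item If $E\subset\R^3$ is convex and $\lambda_j\colon\J_N\to\R$ are increasing, then \eqref{e:main} holds for $m(x)=1_E(\lambda_1(x_1),\lambda_2(x_2),\lambda_3(x_3))$.
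\item If $D=\{\xi_2<g(\xi_1)\}$ with $g$ non-decreasing, or if $D$ is convex, then
\[
T_D\colon L^{p_1}(\R;L^{p_1}(\M))\times L^{p_2}(\R;L^{p_2}(\M))\to L^{p_3'}(\R;L^{p_3'}(\M)).
\]
\end{enumerate}
\end{cor}

Here $g$ may be a singular function or any staircase.

\begin{proof}[Proof of Corollary \ref{cor:fourier}]
A line meets a convex set $E$ in an interval. Hence, for a coordinate vector $v$,
\[
1_E=1_{E+[0,\infty)v}+1_{E-[0,\infty)v}-1_{E+\R v}.
\]
The three sets on the right are convex and monotone in the direction $v$, and they keep any monotonicity that $E$ has in the other directions. Three applications write $1_E$ as a signed sum of $27$ monotone indicators, which gives (1). In (2), the set $\{x\in\R^3:(x_1-x_2,x_2-x_3)\in D\}$ has a monotone indicator in the first case and is convex in the second. We conclude by the transference of Proposition \ref{p:transfer}.
\end{proof}

A sequence $x_N$ converges to $x$ \emph{bilaterally almost uniformly} (b.a.u.) if for every $\eps>0$ there is a projection $e\in\M$ with $\tau(1-e)<\eps$ and $\|e(x_N-x)e\|_\infty\to0$. This is the usual substitute for almost everywhere convergence.

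\begin{thm}\label{thm:erg}
Suppose that $\tau(1)=1$.
\begin{enumerate}
\item For all unitaries $u_1,u_2,u_3\in\M$ and all $a,b\in\M$, the averages
\[
M_N=\frac1N\sum_{m=0}^{N-1}u_1^m\,a\,u_2^m\,b\,u_3^m
\]
converge b.a.u.\ and in $L^p(\M)$ for every $p<\infty$.
\item If $\alpha,\beta$ are commuting trace preserving automorphisms of $\M$ and $a,b\in L^2(\M)$, then $\frac1N\sum_{m=0}^{N-1}\alpha^m(a)\beta^m(b)$ converges b.a.u.\ and in $L^1(\M)$. If $a,b\in\M$, it converges in $L^p(\M)$ for every $p<\infty$.
\end{enumerate}
\end{thm}

The case $\beta=\alpha^2$ answers the question of \cite{AET}. Neither theorem extends to a higher degree of linearity, see Section \ref{s:max}.

\subsection{Proof techniques and novelties}
Time-frequency analysis starts from a Whitney decomposition of the symbol, whose projections are then arranged into a few grids. The boundary of a monotone set has no scales from which to build such grids. We instead cut the set into curved tetrahedra, using the inscribed triangles familiar from the theory of planar webs \cite{BB}. This writes its indicator as a \emph{signed} sum of boxes whose faces are exactly nested in all three coordinate planes.

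Each $a_j$ is then decomposed by removing the excess of the singular values of its blocks over a threshold, from the smallest blocks up. A single step is singular value thresholding \cite{CCS}, and the iteration is a discrete form of Moreau's sweeping process \cite{Mo}. The pieces are summed by sizes and counts, as in \cite{LT}. The main difficulty is that two tetrahedra share each face and subdivide it in unrelated ways. Treating the two sides separately would lose a constant factor in every generation. We avoid this by running the decomposition a second time, on the excess only.

We owe to the recent work of OpenAI on the triangular Hilbert transform \cite{OAI1,OAI2} the idea that a sum of cyclic traces can be controlled through the singular values of blocks. The trace formulation appears earlier in \cite{KTZ}. Theorem \ref{thm:main} does not use the energy of \cite{OAI1}, but Theorem \ref{thm:erg} does. The functional $\tau(A^{3/2})$, the form of the trace inequality \eqref{e:trace} and the idea of estimating the jumps of the energy come from there. We apply them to spectral blocks rather than spatial ones, replace the heat flow by an algebraic inequality, and bound the gradient of the energy in the operator norm.

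\section{Definitions and preliminaries}

\subsection{Vinogradov notation}
The notation $A\lesssim B$ means $A\le CB$, where $C$ depends at most on the exponents and on parameters shown as subscripts.

\subsection{Operators and rectangles}
For background on $L^p(\M)$ see \cite{PX}. We write $\|\cdot\|_p$ for its norm and $q^\perp=1-q$. All inputs in Sections 2--5 belong to the ideal $\calS$ of elements of $\M$ whose support has finite trace.

For a resolution $e$ and $I\subset\R$, put $e(I)=\sum_{x\in I\cap\J_N}e(x)$. Given two resolutions $e,e'$ and a rectangle $R=I\times I'$, put
\[
a[R]=e(I)\,a\,e'(I').
\]
We say that $a$ is \emph{supported in} $R$ if $a=a[R]$. The map $a\mapsto a[R]$ is a contraction on every $L^p(\M)$ and an orthogonal projection on $L^2(\M)$. Also $a[R][R']=a[R\cap R']$.

A family of rectangles $(R_v)$, indexed by a finite partially ordered set, is \emph{nested} if $R_w\subset R_v$ for $w\preceq v$, and $R_w\cap R_v=\varnothing$ for incomparable $v,w$.

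\subsection{Truncation of singular values}
If $a=v|a|$ is the polar decomposition and $t>0$, the \emph{excess} of $a$ is $\ex_t a=v(|a|-t)_+$. It is supported in any rectangle that supports $a$. By functional calculus,
\begin{equation}\label{e:excess}
\|a-\ex_ta\|_\infty\le t,\qquad \|a\|_2^2-\|a-\ex_ta\|_2^2=2t\|\ex_ta\|_1+\|\ex_ta\|_2^2.
\end{equation}

\begin{lem}\label{l:sweep}
Let $(R_v)$ be nested, $a\in\calS$ and $t>0$. There are $d_v$ supported in $R_v$ such that
\[
\Big\|a[R_v]-\sum_{w\preceq v}d_w\Big\|_\infty\le t\quad\text{for all }v,\qquad
\sum_v\big(2t\|d_v\|_1+\|d_v\|_2^2\big)\le\|a\|_2^2.
\]
If $t\ge\|a\|_\infty$, then all $d_v$ vanish.
\end{lem}

\begin{proof}
List the indices as $v_1,v_2,\dots$ so that smaller ones come first. Put $a^0=a$, $d_{v_i}=\ex_t(a^{i-1}[R_{v_i}])$ and $a^i=a^{i-1}-d_{v_i}$. An index listed before $v_i$ is below $v_i$ or incomparable with it. Hence $a^i[R_{v_i}]=a[R_{v_i}]-\sum_{w\preceq v_i}d_w$. By \eqref{e:excess} this operator has norm at most $t$, and $\|a^{i-1}\|_2^2-\|a^i\|_2^2=2t\|d_{v_i}\|_1+\|d_{v_i}\|_2^2$. Now sum over $i$.
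\end{proof}

\begin{lem}\label{l:defect}
Let $h_i$ be finitely many operators supported in disjoint rectangles, with $\|h_i\|_\infty\le t$. Then $h=\sum h_i$ satisfies
\[
\|\ex_th\|_2^2\le2t\Big(\sum_i\|h_i\|_1-\|h\|_1\Big).
\]
\end{lem}

\begin{proof}
For $s>0$ let $q_i=1_{(s,\infty)}(|h_i|)$ and $q=\bigvee q_i$. The operators $h_iq_i^\perp$ are supported in disjoint rectangles, and $hq^\perp=(\sum h_iq_i^\perp)q^\perp$. Therefore
\[
\tau(\min(|h|,s)^2)\le\|hq^\perp\|_2^2+s^2\tau(q)\le\sum_i\big(\|h_iq_i^\perp\|_2^2+s^2\tau(q_i)\big)=\sum_i\tau(\min(|h_i|,s)^2).
\]
Also $\|h\|_2^2=\sum\|h_i\|_2^2$. The claim follows from the identity
\[
\int_0^t\min(u,s)^2\frac{\ud s}{2s^2}+\frac{u^2}{2t}=u+\frac{(u-t)_+^2}{2t},\qquad u\ge0.\qedhere
\]
\end{proof}

\section{Trees of cells and the boundedness of monotone truncations}

After reversing some of the orders we may assume that $m$ is non-increasing in each variable. By the layer cake formula it suffices to treat $m=1_\Omega$, where $\Omega\subset\J_N^3$ is non-empty and closed under decreasing the coordinates. We fix such a set. Indices $j\in\{1,2,3\}$ are read cyclically.

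\subsection{Cells}
For $x\in\R^3$ define
\[
F(x)=\min_{y\in\Omega}\max_j(x_j-y_j)-\frac12+\frac{x_1+x_2+x_3}{10N}.
\]
Then $F<0$ on $\Omega$ and $F>0$ on $\J_N^3\setminus\Omega$. In each variable the difference quotients of $F$ lie in $[\frac1{10N},2]$.

A \emph{cell} $Q$ is specified by its \emph{vertex}, a point $v\in\R^3$ with $F(v)\ne0$. The vertex determines a point $w$ by
\[
F(w_1,v_2,v_3)=F(v_1,w_2,v_3)=F(v_1,v_2,w_3)=0.
\]
The numbers $w_j-v_j$ all have the sign $\eps_Q=-\operatorname{sgn}F(v)$. Let $I_j(Q)$ be the interval between $v_j$ and $w_j$, closed on the left and open on the right. Put
\[
B(Q)=\prod_{j=1}^3 I_j(Q),\qquad \Delta(Q)=\{x\in B(Q):\eps_QF(x)<0\}.
\]

There is a point $z$ in the interior of $B(Q)$ such that
\begin{equation}\label{e:mid}
F(z_1,z_2,v_3)=F(z_1,v_2,z_3)=F(v_1,z_2,z_3)=0.
\end{equation}
Indeed, let $z_1$ move from $v_1$ to $w_1$, and determine $z_2,z_3$ by the vanishing of the first two expressions. Then $(z_2,z_3)$ moves continuously, and strictly monotonically in each coordinate, from $(w_2,w_3)$ to $(v_2,v_3)$. Thus the third expression changes sign.

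The cell $Q$ has four children, which form the set $\ch(Q)$. The child $Q_\circ$ has vertex $z$. The vertex of the child $Q_j$ is $v$ with $v_j$ replaced by $z_j$. The point $z_j$ splits $I_j(Q)$ into the half-open intervals $I_j^0$, next to $v_j$, and $I_j^1$, next to $w_j$. By \eqref{e:mid},
\begin{equation}\label{e:children}
\begin{aligned}
&I_j(Q_\circ)=I_j^0,&&\eps_{Q_\circ}=-\eps_Q,\\
&I_j(Q_j)=I_j^1,\quad I_i(Q_j)=I_i^0\ \ (i\ne j),\qquad&&\eps_{Q_j}=\eps_Q.
\end{aligned}
\end{equation}

The sides of any $B(Q)$ are comparable within the factor $20N$. Applying this to $Q_\circ$ and $Q_j$ shows that $|I_j^0|$ and $|I_j^1|$ are comparable within the factor $(20N)^2$. Hence diameters tend to zero uniformly under repeated subdivision. The closure of every $B(Q)$ meets $\{F=0\}$, and this set has positive distance from $\J_N^3$. Start from the cell $O$ with vertex $0$, and subdivide until the boxes of the last generation miss $\J_N^3$. Let $\T$ be the resulting finite tree and $\T'$ the set of its cells that are not leaves. For a leaf we put $\ch(Q)=\varnothing$. No estimate below depends on the depth of $\T$.

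\begin{lem}\label{l:rep}
On $\J_N^3$ we have $1_\Omega=\sum_{Q\in\T'}\eps_Q1_{B(Q_\circ)}$.
\end{lem}

\begin{proof}
The point $z$ splits $B(Q)$ into eight boxes, four of which belong to the children. A point $x$ of the other four has $x_j\in I_j^1$ for at least two indices $j$, so $\eps_QF(x)\ge0$ by \eqref{e:mid} and monotonicity. Off the zero set of $F$, the sets $\Delta(Q)$ and $\Delta(Q_\circ)$ are complementary in $B(Q_\circ)$. Thus, on $\J_N^3$,
\[
\eps_Q1_{\Delta(Q)}=\eps_Q1_{B(Q_\circ)}+\sum_{P\in\ch(Q)}\eps_P1_{\Delta(P)}.
\]
Iterate this, noting that $\eps_O=1$ and $\Delta(O)\cap\J_N^3=\Omega$.
\end{proof}

Fix $j$ and define
\[
R_j(Q)=I_j(Q)\times I_{j+1}(Q),\qquad W_j(Q)=R_j(Q_\circ)=R_j(Q_{j+2}).
\]
We call $Q_\circ,Q_{j+2}$ the \emph{inner} children of $Q$, and $Q_j,Q_{j+1}$ the \emph{outer} children. The rectangles $W_j(Q)$, $R_j(Q_j)$, $R_j(Q_{j+1})$ are disjoint subsets of $R_j(Q)$. Write $P\prec Q$ if $P$ is an inner child of $Q$ or a descendant of one. These notions depend on $j$.

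\begin{lem}\label{l:nested}
The family $(W_j(Q))_{Q\in\T'}$ is nested for the order $\preceq$.
\end{lem}

\begin{proof}
Let $j=1$, the other cases being the same. Let $S(Q)$ consist of those $(x_1,x_2)\in R_1(Q)$ for which $F(x_1,x_2,v_3)<0$ if $\eps_Q=1$, and $F(x_1,x_2,v_3)\ge0$ if $\eps_Q=-1$. By \eqref{e:mid}, $W_1(Q)\subset S(Q)$. An outer child $P$ has the same sign and the same $v_3$ as $Q$, so $S(P)=S(Q)\cap R_1(P)$. The two inner children have opposite signs and their vertices share the third coordinate $z_3$, so their sets $S$ partition $W_1(Q)$.

Hence the sets $S(P)$, $P\in\ch(Q)$, are disjoint subsets of $S(Q)$. It follows that $W_1(P)\subset W_1(Q)$ if $P\prec Q$. It also follows that $W_1(P)\cap W_1(Q)=\varnothing$ if $P$ is an outer child of $Q$ or descends from one, or if $P\neq Q$ and neither cell descends from the other.
\end{proof}

\subsection{Model forms}
For objects carrying the index $j$, blocks and supports refer to the resolutions $e_j,e_{j+1}$. A \emph{$j$-family} is a collection $g=(g_Q)_{Q\in\T'}$ with $g_Q$ supported in $W_j(Q)$. If $g^j$ is a $j$-family for $j=1,2,3$, we put
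\[
\calL(g^1,g^2,g^3)=\sum_{Q\in\T'}\eps_Q\,\tau(g^1_Qg^2_Qg^3_Q).
\]
By Lemma \ref{l:rep}, this equals $\Lambda_{1_\Omega}(a_1,a_2,a_3)$ when $g^j_Q=a_j[W_j(Q)]$.

\begin{defn}\label{d:types}
Let $g$ be a $j$-family, and let $u_Q$, $Q\in\T$, be operators supported in $R_j(Q)$. Suppose that all $g_Q$ and $u_Q$ have operator norm at most $t$. We say that $g$ is \emph{hereditary with size $t$ and count $\nu$} if the $u_Q$ can be chosen so that
\[
\sum_{Q\in\T'}\big\|g_Q-u_Q[W_j(Q)]\big\|_1+\sum_{Q\in\T'}\sum_{P\in\ch(Q)}\big\|u_P-u_Q[R_j(P)]\big\|_1\le t\nu.
\]
We say that $g$ is \emph{additive with size $t$ and count $\nu$} if they can be chosen so that
\[
\sum_{Q\in\T'}\big\|g_Q-u_{Q_\circ}-u_{Q_{j+2}}\big\|_1+\sum_{Q\in\T}\Big\|u_Q-\sum_{P\in\ch(Q)}u_P\Big\|_1\le t\nu.
\]
\end{defn}

The next two propositions are proved in Sections \ref{s:model} and \ref{s:dec}.

\begin{prop}\label{p:model}
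Suppose that one of $g^1,g^2,g^3$ is additive and the other two are hereditary, with sizes $t_1,t_2,t_3$ and a common count $\nu$. Then
$|\calL(g^1,g^2,g^3)|\lesssim t_1t_2t_3\nu$.
\end{prop}

Fix $j$. Add to $(\T',\preceq)$ a largest element $\infty$, with $W_j(\infty)=R_j(O)$. Given $a\in\calS$ and $t>0$, let $d^t_Q$ be the operators that Lemma \ref{l:sweep} provides for this nested family, and set
\begin{equation}\label{e:gt}
g_Q^t=a[W_j(Q)]-\sum_{P\preceq Q}d_P^t.
\end{equation}

\begin{prop}\label{p:dec}
The $j$-family $g^t$ is hereditary with size $2t$, and $g^{2t}-g^t$ is additive with size $6t$. Both have count $\lesssim t^{-2}\|a\|_2^2$.
\end{prop}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $a_j\in\calS$ be non-zero. For $k\in\Z$, let $g^{j,k}$ be the $j$-family \eqref{e:gt} of $a_j$ at the level $2^{-k}\|a_j\|_2$, and put
\[
s_k(a)=\min(\|a\|_\infty,2^{-k}\|a\|_2).
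\]
If the level is at least $\|a_j\|_\infty$, then $g^{j,k}_Q=a_j[W_j(Q)]$. This family is hereditary with size $\|a_j\|_\infty$ and count $0$, by the choice $u_Q=a_j[R_j(Q)]$. Together with Proposition \ref{p:dec}, this shows that for every $k$ the families $g^{j,k}$ and $g^{j,k+1}$ are hereditary and their difference is additive, all with size $6s_k(a_j)$ and count $\lesssim4^k$.

The numbers $\calL(g^{1,k},g^{2,k},g^{3,k})$ equal $\Lambda_{1_\Omega}(a_1,a_2,a_3)$ for very negative $k$ and tend to $0$ as $k\to\infty$. We telescope, changing one family at a time. Proposition \ref{p:model} gives
\begin{equation}\label{e:restricted}
|\Lambda_{1_\Omega}(a_1,a_2,a_3)|\lesssim\sum_{k\in\Z}4^k\prod_{j=1}^3s_k(a_j)=\sum_{k\in\Z}\prod_{j=1}^34^{k/p_j}s_k(a_j).
\end{equation}

It remains to interpolate. By density we may assume that each $|a_j|$ has finite spectrum. Write $a=a_j$, $p=p_j$ and $q_l=1_{(2^{l-1},2^l]}(|a|)$. For $n\in\Z$, let $a^n$ be the sum of $aq_l$ over those $l$ with $4^{n-1}<\tau(q_l)\le4^n$. Let $\lambda_n$ be the largest $2^l$ that occurs in this sum, or $0$ if the sum is empty. Then $a=\sum_na^n$ and
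\[
s_k(a^n)\le2\lambda_n\min(1,2^{n-k}),\qquad\sum_n4^n\lambda_n^p\lesssim\|a\|_p^p.
\]
So the sequence $k\mapsto4^{k/p}\sum_ns_k(a^n)$ is dominated by the convolution of $(4^{n/p}\lambda_n)_n$ with $(2\cdot4^{n/p}\min(1,2^{-n}))_n$. The last sequence is summable because $2<p<\infty$. Hence the convolution has $\ell^p$ norm $\lesssim\|a\|_p$. Apply \eqref{e:restricted} to each triple $(a_1^{n_1},a_2^{n_2},a_3^{n_3})$, sum, and use H\"older's inequality in $k$.
\end{proof}

\section{Boundedness of the model forms}\label{s:model}

We prove Proposition \ref{p:model}. By cyclic symmetry we may assume that $g^2$ is the additive family. Let $a_Q,b_Q,c_Q$ be the operators $u_Q$ of Definition \ref{d:types} for $g^1,g^2,g^3$. We first majorize $b_Q$ by positive operators that are bounded and almost additive. Let $\Tr$ be the unnormalized trace of $M_2(\M)$ and put
\[
\beta_Q=\begin{pmatrix}0&b_Q\\b_Q^*&0\end{pmatrix}.
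\]

\begin{lem}\label{l:major}
There are positive diagonal matrices $r_Q=\rho_Q\oplus\rho_Q'$ and $y_Q$, $Q\in\T$, such that $r_Q$ has support under $e_2(I_2(Q))\oplus e_3(I_3(Q))$ and
\[
\pm\beta_Q\le r_Q\le7t_2,\qquad\sum_{P\in\ch(Q)}r_P\le r_Q+y_Q,\qquad\Tr r_O+\frac12\sum_{Q\in\T}\Tr y_Q\le2t_2\nu.
\]
\end{lem}

\begin{proof}
We work from the leaves up. Write $t=t_2$, $\beta=\beta_Q$ and $d=b_Q-\sum_{P\in\ch(Q)}b_P$. The matrix $r=\sum_{P\in\ch(Q)}r_P+(|d^*|\oplus|d|)$ satisfies $\pm\beta\le r$. With $q=1_{(6t,\infty)}(r)$, define
\[
r_Q=rq^\perp+2tq+t^{-1}q^\perp\beta q\beta q^\perp,\qquad y_Q=rq.
\]
These matrices are diagonal, and $r_Q$ has the required support. Since $\|\beta\|_\infty\le t$, we have $r_Q\le7t$. Also $r\le r_Q+y_Q$. The inequality $\pm\beta\le r_Q$ is the sum of
\[
\pm q^\perp\beta q^\perp\le rq^\perp,\qquad\pm q\beta q\le tq,\qquad\pm(q\beta q^\perp+q^\perp\beta q)\le tq+t^{-1}q^\perp\beta q\beta q^\perp,
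\]
the last of which is a rearrangement of $|tq\mp q\beta q^\perp|^2\ge0$. Finally, $\Tr r_Q\le\Tr(rq^\perp)+3t\Tr q$ and $6t\Tr q\le\Tr y_Q$. Thus
\[
\Tr r_Q+\tfrac12\Tr y_Q\le\Tr r=\sum_{P\in\ch(Q)}\Tr r_P+2\|d\|_1,
\]
and we sum over $Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:model}]
For $P\in\ch(Q)$ define
\[
f_P=e_1\big(I_1(Q)\setminus I_1(P)\big),\qquad\omega_P=\tau(f_Pa_Qb_Pc_Q),
\]
and for $Q\in\T$ define $\theta_Q=\tau(a_Qb_Qc_Q)$.

\textbf{Step 1.} We reduce matters to the terms $\omega_P$. Write $\approx$ for equality up to errors whose absolute values have sum $\lesssim t_1t_2t_3\nu$ over the tree. Each such relation below follows from Definition \ref{d:types} and $|\tau(xyz)|\le\|x\|_1\|y\|_\infty\|z\|_\infty$. As $b_P$ is supported in $R_2(P)$,
\[
\tau(a_Qb_Pc_Q)-\omega_P=\tau\big(a_Q[R_1(P)]\,b_P\,c_Q[R_3(P)]\big)\approx\theta_P.
\]
Hence $\theta_Q\approx\sum_{P\in\ch(Q)}(\theta_P+\omega_P)$ for all $Q\in\T$, leaves included. Only $Q_\circ$ has the sign opposite to that of $Q$. Therefore
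\[
\theta_O=\sum_{Q\in\T}\Big(\eps_Q\theta_Q-\sum_{P\in\ch(Q)}\eps_P\theta_P\Big)
=\sum_{Q\in\T'}\eps_Q\Big(2\theta_{Q_\circ}+\sum_{P\in\ch(Q)}\omega_P\Big)+O(t_1t_2t_3\nu).
\]
On the other hand, $I_1^0=I_1(Q_\circ)=I_1(Q)\setminus I_1(Q_1)$ by \eqref{e:children}, so
\[
\tau(g_Q^1g_Q^2g_Q^3)\approx\tau\big(e_1(I_1^0)a_Q(b_{Q_\circ}+b_{Q_1})c_Q\big)\approx\theta_{Q_\circ}+\omega_{Q_1}.
\]
Additivity gives $\|b_O\|_1\le t_2\nu$, whence $|\theta_O|\le t_1t_2t_3\nu$. Eliminating $\sum\eps_Q\theta_{Q_\circ}$ between the last two displays, we obtain
\[
|\calL(g^1,g^2,g^3)|\lesssim t_1t_2t_3\nu+\sum_{P\ne O}|\omega_P|.
\]

\textbf{Step 2.} Since $r_P+\beta_P\ge0$, the Cauchy--Schwarz inequality gives
\[
|\omega_P|\le\tau(f_Pa_Q\rho_Pa_Q^*)^{1/2}\,\tau(f_Pc_Q^*\rho_P'c_Q)^{1/2}.
\]
Put $\kappa_Q=\tau(a_Q\rho_Qa_Q^*)\ge0$. By the support of $\rho_P$ and the bound $\rho_P\le7t_2$,
\begin{align*}
\tau(f_Pa_Q\rho_Pa_Q^*)&=\tau(a_Q\rho_Pa_Q^*)-\tau\big(a_Q[R_1(P)]\,\rho_P\,a_Q[R_1(P)]^*\big)\\
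&\le\tau(a_Q\rho_Pa_Q^*)-\kappa_P+14t_1t_2\big\|a_P-a_Q[R_1(P)]\big\|_1.
\end{align*}
By Lemma \ref{l:major}, $\sum_{P\in\ch(Q)}\tau(a_Q\rho_Pa_Q^*)\le\kappa_Q+t_1^2\Tr y_Q$. When we sum over the tree the terms $\kappa$ telescope, and
\[
\sum_{Q\in\T'}\sum_{P\in\ch(Q)}\tau(f_Pa_Q\rho_Pa_Q^*)\le t_1^2\Tr r_O+t_1^2\sum_Q\Tr y_Q+14t_1^2t_2\nu\lesssim t_1^2t_2\nu.
\]
The same argument, with $c_Q^*$ and $\rho'_Q$ in place of $a_Q$ and $\rho_Q$, bounds the sum of the terms $\tau(f_Pc_Q^*\rho_P'c_Q)$ by $Ct_3^2t_2\nu$. Thus $\sum|\omega_P|\lesssim t_1t_2t_3\nu$.
\end{proof}

\section{Decomposition into hereditary and additive families}\label{s:dec}

We prove Proposition \ref{p:dec}. The index $j$ is fixed and dropped from $R_j$ and $W_j$.

Delete from $\T$ the edges that join a cell to its inner children. Each remaining component $\B$ is a binary tree. For $Q\in\B$, write $P\le Q$ if $P\in\B$ is $Q$ or a descendant of $Q$. The family $(R(Q))_{Q\in\B}$ is nested for $\le$. For $P\in\B\cap\T'$ and $Q\in\B$, the rectangle $W(P)$ is contained in $R(Q)$ if $P\le Q$, and is disjoint from $R(Q)$ otherwise.

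The top of $\B$ is either an inner child of a cell $\pi(\B)$, or it is $O$, in which case we put $\pi(\B)=\infty$. Each $\pi$ arises from at most two components. The cells of $\T'$ in these components are exactly the $\preceq$-maximal elements of $\{P\in\T':P\prec\pi\}$. In particular, their rectangles $W(P)$ are disjoint.

\begin{proof}[Proof of Proposition \ref{p:dec}]
\textbf{The hereditary family.} Write $g=g^t$ and $d=d^t$. Fix $\B$ and let $\pi=\pi(\B)$. For $Q\in\B\cap\T'$, every $P\prec\pi$ in $\T'$ satisfies $P\preceq Q$ or is incomparable with $Q$. So \eqref{e:gt} and Lemma \ref{l:nested} give
\begin{equation}\label{e:parent}
g_Q=(g_\pi+d_\pi)[W(Q)].
\end{equation}
Apply Lemma \ref{l:sweep} to the operator $d_\pi$ and the family $(R(Q))_{Q\in\B}$, at the level $t$. Call the resulting operators $d'_Q$, and put
\[
u_Q=g_\pi[R(Q)]+\Big(d_\pi[R(Q)]-\sum_{P\le Q}d_P'\Big),\qquad Q\in\B.
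\]
Then $\|u_Q\|_\infty\le2t$. Summing over all components,
\[
\sum_{Q\in\T}\|d'_Q\|_1\le\frac1t\sum_\pi\|d_\pi\|_2^2\le\frac{\|a\|_2^2}t.
\]
Let $Q\in\T'$. By \eqref{e:parent}, $g_Q-u_Q[W(Q)]=d'_Q[W(Q)]$. If $P$ is an outer child of $Q$, then $u_P-u_Q[R(P)]=d'_Q[R(P)]$. If $P$ is an inner child with component $\B'$, then $R(P)=W(Q)$ and $\pi(\B')=Q$, so that
\[
u_P-u_Q[R(P)]=d'_Q[W(Q)]+d_Q-\sum_{P'\in\B'}d'_{P'}.
\]
Each $d_Q$ and each $d'_Q$ occurs a bounded number of times in these formulas. The sum in Definition \ref{d:types} is therefore $\lesssim\|a\|_2^2/t$, as required.

\textbf{The additive family.} For $Q\in\T'$ let $h_Q=g_Q^{2t}-g_Q^t$ and $b_Q=d_Q^t-d_Q^{2t}$. Then
\[
h_Q=\sum_{P\preceq Q}b_P,\qquad\|h_Q\|_\infty\le3t,\qquad\sum_Q\|b_Q\|_1\le\frac{\|a\|_2^2}t.
\]
Put $h_Q=0$ for leaves, and define
\[
h_\B=\sum_{Q\in\B}h_Q,\qquad\gamma_\B=\sum_{Q\in\B}\|h_Q\|_1-\|h_\B\|_1.
\]
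If $\B',\B''$ are the components of the inner children of $Q\in\T'$, then
\begin{equation}\label{e:hsplit}
h_Q=b_Q+h_{\B'}+h_{\B''}.
\end{equation}
Taking $L^1$ norms and summing over $Q$ gives $\sum_\B\gamma_\B\le\sum_Q\|b_Q\|_1$.

Fix $\B$ and let $y=\ex_{3t}h_\B$. By Lemma \ref{l:defect}, $\|y\|_2^2\le6t\gamma_\B$. Apply Lemma \ref{l:sweep} to $y$ and $(R(Q))_{Q\in\B}$ at the level $3t$. It gives operators $d''_Q$ with $\sum_{Q\in\B}\|d''_Q\|_1\le\gamma_\B$. For $Q\in\B$ define
\[
u_Q=\sum_{P\le Q}(h_P-d''_P)=(h_\B-y)[R(Q)]+\Big(y[R(Q)]-\sum_{P\le Q}d''_P\Big).
\]
The second expression shows that $\|u_Q\|_\infty\le6t$. For a leaf, $u_Q=-d''_Q$. For $Q\in\T'$, the first expression and \eqref{e:hsplit} give
\begin{align*}
h_Q-u_{Q_\circ}-u_{Q_{j+2}}&=b_Q+\sum_{P\in\B'\cup\B''}d''_P,\\
u_Q-\sum_{P\in\ch(Q)}u_P&=(h_Q-u_{Q_\circ}-u_{Q_{j+2}})-d''_Q.
\end{align*}
The $L^1$ norms of all these terms have sum $\lesssim\|a\|_2^2/t$.
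\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Convergence of bilinear ergodic averages}

In this section $\tau(1)=1$.

\subsection{The energy}
For positive $A,B\in\M$ put
\[
\Phi(A)=\tau(A^{3/2}),\qquad\Gamma(A,B)=\Phi(A+B)-\Phi(A)-\Phi(B).
\]
Along a $C^1$ path of positive operators we have $\frac{\mathrm d}{\mathrm ds}\Phi(A_s)=\frac32\tau(A_s^{1/2}\dot A_s)$, by polynomial approximation. The square root is operator monotone, so $\Gamma$ is non-decreasing in each argument. In particular $\Gamma\ge0$, and
\begin{equation}\label{e:super}
\begin{split}
\Gamma(A_0,B)+\Gamma(A_1,B)&\le\Gamma(A_0,B)+\Gamma(A_1,A_0+B)\\
&=\Gamma(A_0+A_1,B)+\Gamma(A_0,A_1).
\end{split}
\end{equation}
For a projection $e$ we have $\Phi(eAe)=\Phi(A^{1/2}eA^{1/2})$. So $\Gamma\ge0$ also gives
\begin{equation}\label{e:pinch}
\Phi(eAe)+\Phi(e^\perp Ae^\perp)\le\Phi(A).
\end{equation}
Define
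\[
G(x,y,z)=\Gamma(x^*x,yy^*)+\Gamma(y^*y,zz^*)+\Gamma(z^*z,xx^*).
\]
The next lemma is a counterpart of the mixed trace estimate of \cite{OAI1}.

\begin{lem}
For all $x,y,z\in\M$,
\begin{equation}\label{e:trace}
|\tau(xyz)|\lesssim G(x,y,z).
\end{equation}
\end{lem}

\begin{proof}
Let $p=1_{(t^2,\infty)}(A)$, $q=1_{(t^2,\infty)}(B)$ and $e=p\vee q$. Since $\tau(e)\le\tau(p)+\tau(q)$,
\[
\tau((A+B-t^2)_+)\ge\tau(e(A+B-t^2))\ge\tau((A-t^2)_+)+\tau((B-t^2)_+)+\tau(pBq^\perp).
\]
As $u^{3/2}=\frac32\int_0^\infty(u-t^2)_+\ud t$, it follows that $\Gamma(A,B)\ge\int_0^\infty\tau(pBq^\perp)\ud t$. Apply this with $B/16$ in place of $B$, and split the integral into the intervals $(\lambda/4,\lambda/2)$, $\lambda\in2^\Z$. By the monotonicity of $\Gamma$,
\begin{equation}\label{e:lower}
\sum_{\lambda\in2^\Z}\lambda\,\tau\big(1_{(\lambda^2/4,\infty)}(A)\,B\,1_{[0,\lambda^2]}(B)\big)\lesssim\Gamma(A,B).
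\end{equation}
Put $x_\lambda=x1_{[0,\lambda]}(|x|)$, and likewise for $y,z$. Then $\tau(xyz)$ is the sum over $\lambda\in2^\Z$ of
\[
\tau\big((x_\lambda-x_{\lambda/2})y_\lambda z_\lambda\big)+\tau\big(x_{\lambda/2}(y_\lambda-y_{\lambda/2})z_\lambda\big)+\tau\big(x_{\lambda/2}y_{\lambda/2}(z_\lambda-z_{\lambda/2})\big).
\]
The first term has modulus at most
\[
\lambda\big\|1_{(\lambda/2,\infty)}(|x|)\,y_\lambda\big\|_2^2+\lambda\big\|z_\lambda1_{(\lambda/2,\infty)}(|x^*|)\big\|_2^2.
\]
We sum this by \eqref{e:lower}, with $(A,B)=(x^*x,yy^*)$ and $(A,B)=(xx^*,z^*z)$. The other two terms are cyclic variants. In them some of the truncations are at $\lambda/2$, which only decreases the $L^2$ norms.
\end{proof}

\subsection{Sums over spectral blocks}
Fix unitaries $u_1,u_2,u_3$ and contractions $a,b\in\M$. For $n\ge0$ and $0\le i<2^n$, let $e_r^n(i)$ be the spectral projection of $u_r$ for the arc $\{e^{2\pi\mathrm i\theta}:i\le2^n\theta<i+1\}$. In generation $n$ we write
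\[
a_{ij}=e_1^n(i)ae_2^n(j),\qquad b_{jk}=e_2^n(j)be_3^n(k),\qquad c_{ki}=e_3^n(k)ce_1^n(i).
\]
For a triple $T=(i,j,k)$ of generation $n$, let $\ell(T)$ be the distance from $i+j+k$ to $2^n\Z$. Halving the three arcs produces eight children $T'$, and
\begin{equation}\label{e:ell}
|\ell(T')-2\ell(T)|\le3.
\end{equation}
Given an integer $L\ge5$, define
\[
V_n(c)=\sum_{5\le\ell(T)\le L}|\tau(a_{ij}b_{jk}c_{ki})|,
\]
where the sum is over triples of generation $n$.

\begin{prop}\label{p:jump}
Let $(c_n)_{n\ge0}$ be a finitely supported sequence of contractions with $c_0=0$ and $\sum_n\|c_{n+1}-c_n\|_1\le K$, where $K\ge1$. Then $\sum_nV_n(c_n)\lesssim_L K^{1/2}$.
\end{prop}

\begin{proof}
\textbf{Step 1.} First let $c$ be fixed, and write $G_T=G(a_{ij},b_{jk},c_{ki})$. For a block $x$, let $\delta(x)$ be $\|x\|_3^3$ minus the sum of $\|x'\|_3^3$ over its four sub-blocks $x'$. We claim that
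\begin{equation}\label{e:Gsplit}
\sum_{T'\in\ch(T)}G_{T'}\le G_T+3\big(\delta(a_{ij})+\delta(b_{jk})+\delta(c_{ki})\big).
\end{equation}
Consider $\Gamma(x^*x,yy^*)$ with $x=a_{ij}$ and $y=b_{jk}$. Halve the arc $j$ and apply \eqref{e:pinch} to $x^*x+yy^*$. Then halve the arc $i$, and then the arc $k$, applying \eqref{e:super} each time. At each halving the sums of $\|\cdot\|_3^3$ over the current pieces of $x$ and of $y$ can only drop. The sum of the terms $\Gamma$ grows by at most these drops, the last of which is counted twice, once for each half of $i$. So the total growth is at most $\delta(x)+2\delta(y)$. Adding the three cyclic terms proves \eqref{e:Gsplit}.

Let $w(T)=(L+1-\max(\ell(T),4))_+$. By \eqref{e:ell}, each child satisfies $w(T')\le w(T)$, and $w(T')+1\le w(T)$ if $5\le\ell(T')\le L$. If two of the indices $i,j,k$ are fixed, the sum of $w(T)$ over the third is at most $(L+1)^2$. In generation $n$ define
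\[
E_n(c)=\sum_Tw(T)G_T+3(L+1)^2\Big(\sum_{i,j}\|a_{ij}\|_3^3+\sum_{j,k}\|b_{jk}\|_3^3+\sum_{k,i}\|c_{ki}\|_3^3\Big)\ge0.
\]
Multiply \eqref{e:Gsplit} by $w(T)$, sum over $T$, and use \eqref{e:trace}. This gives
\begin{equation}\label{e:drop}
V_{n+1}(c)\lesssim E_n(c)-E_{n+1}(c).
\end{equation}

\textbf{Step 2.} We show that
\begin{equation}\label{e:lip}
|E_n(c)-E_n(c')|\lesssim_L\eta\|c-c'\|_1\qquad\text{if }\|c\|_\infty,\|c'\|_\infty\le\eta\le1.
\end{equation}
Group the triples by $l=i+j+k$ modulo $2^n$. Up to terms independent of $c$, $E_n(c)$ is then a combination of $O_L(1)$ sums with coefficients $O_L(1)$. Each sum has the form
\[
\sum_{k,i}\Phi(A_{ki}+c_{ki}c_{ki}^*),\qquad\text{where }A_{ki}=0\ \text{ or }\ A_{ki}=b_{jk}^*b_{jk},\ j\equiv l-i-k,
\]
or the adjoint form, with $c_{ki}^*c_{ki}$ and $a_{ij}a_{ij}^*$, which is treated in the same way. Let $S_{ki}=(A_{ki}+c_{ki}c_{ki}^*)^{1/2}$. The derivative of the displayed sum in the direction $d$ is $3\operatorname{Re}\tau(d^*\sum S_{ki}c_{ki})$. Moreover
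\[
\Big\|\sum_{k,i}S_{ki}c_{ki}\Big\|_\infty\le\Big\|\sum_{k,i}S_{ki}^2\Big\|_\infty^{1/2}\Big\|\sum_{k,i}c_{ki}^*c_{ki}\Big\|_\infty^{1/2}\le\sqrt2\,\eta,
\]
because $\sum c_{ki}^*c_{ki}=\sum_ie_1^n(i)c^*ce_1^n(i)$ and $\sum S_{ki}^2\le\sum_ke_3^n(k)(b^*b+cc^*)e_3^n(k)$. Integration along the segment from $c$ to $c'$ proves \eqref{e:lip}.

Now apply \eqref{e:drop} to $\eta c_{n+1}$ and \eqref{e:lip} to $\eta c_n,\eta c_{n+1}$. Summing over $n$,
\[
\eta\sum_nV_n(c_n)\lesssim_LE_0(0)+\eta^2K\lesssim_L1+\eta^2K.
\]
Take $\eta=K^{-1/2}$.
\end{proof}

Let $\gamma(n_0)$ be the supremum of $\sum_nV_n(c_n)$ over the sequences of Proposition \ref{p:jump} that have $K=2$ and vanish for $n\le n_0$. Then
\begin{equation}\label{e:tail}
\gamma(n_0)\to0\qquad\text{as }n_0\to\infty.
\end{equation}
Indeed, $\gamma$ is non-increasing. If it stayed above some $\eps>0$, we could add $K$ such sequences with disjoint supports and obtain $\eps K\lesssim_LK^{1/2}$ for every $K$.

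\subsection{Proof of the ergodic theorem}
For $X\subset\M$ let
\[
[X]=\sup\Big\{\sum_r|\tau(x_rq_r)|:x_r\in X,\ q_r\in\M_+,\ \sum_rq_r\le1\Big\},
\]
with finite sums. This is the dual description of the maximal norm used in \cite{JX}. Note that $[X]\le\sup_{x\in X}\|x\|_\infty$.

\begin{lem}\label{l:bau}
Let $(x_N)$ be a bounded sequence in $\M$, and suppose that the sets $X_{N_0}=\{x_N-x_{N'}:N,N'\ge N_0\}$ satisfy $[X_{N_0}]\to0$. Then $x_N$ converges b.a.u.\ and in $L^p(\M)$ for every $p<\infty$.
\end{lem}

\begin{proof}
Suppose that $[X]\le\eps$. For $q\in\M_+$ define $\psi(q)$ like $[X]$, but with the constraint $\sum q_r\le q$. Then $\psi$ is superadditive and positively homogeneous, and $\psi(q)\le\eps\|q\|_\infty$. The Hahn--Banach sandwich theorem gives a positive functional $\varphi\ge\psi$ with $\varphi(1)\le\eps$. Passing to the normal part of a functional is linear and preserves positivity. So the density $y\in L^1(\M)_+$ of the normal part of $\varphi$ satisfies $\tau(y)\le\eps$, and $\pm\operatorname{Re}x\le y$, $\pm\operatorname{Im}x\le y$ for all $x\in X$.

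Choose $N_k$ and such majorants $y_k$ of $X_{N_k}$ with $\tau(y_k)\le4^{-k}$. Then $(x_N)$ is Cauchy in $L^1(\M)$ and, being bounded, in every $L^p(\M)$ with $p<\infty$. The projection $e=\bigwedge_{k>k_0}1_{[0,2^{-k}]}(y_k)$ has $\tau(e^\perp)\le2^{-k_0}$, and $\|e(x_N-x_{N'})e\|_\infty\le2^{1-k}$ for $k>k_0$ and $N,N'\ge N_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}]
(1) We may assume that $a,b$ are contractions. Let $u_{r,n}=\sum_ie^{2\pi\mathrm i\,i2^{-n}}e_r^n(i)$, so that $\|u_r-u_{r,n}\|_\infty\le2\pi2^{-n}$. For a function $f$ on $[0,1)$ put
\[
A_n(f)=2^{-n}\sum_{m=0}^{2^n-1}f(m2^{-n})\,u_{1,n}^m\,a\,u_{2,n}^m\,b\,u_{3,n}^m.
\]
If $f(\theta)=\sum_l\phi(l)e^{-2\pi\mathrm il\theta}$ is a trigonometric polynomial and $n$ is large, then $A_n(f)=\sum_T\phi(l_T)a_{ij}b_{jk}$. Here $l_T$ is a representative of $i+j+k$ modulo $2^n$ with $|l_T|=\ell(T)$.

Fix $0<\delta<1$. Given $N$, choose $n=n(N)$ with $\lambda=N2^{-n}\in(\delta/2,\delta]$, and let $f_\lambda=\lambda^{-1}1_{[0,\lambda)}$. Then $\|M_N-A_n(f_\lambda)\|_\infty\le6\pi\delta$. The functions $f_\lambda$ form a precompact subset of $L^1[0,1)$, and their Fourier coefficients with $|l|\le4$ are $1+O(\delta)$. So there is a finite set $\mathcal F$ of trigonometric polynomials, all with $\phi(l)=1$ for $|l|\le4$, such that each $f_\lambda$ is within $O(\delta)$ in $L^1$ of some $f\in\mathcal F$. The differences $f_\lambda-f$ have uniformly bounded variation, so the Riemann sums of $|f_\lambda-f|$ converge uniformly. Hence, for all large $N$,
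\begin{equation}\label{e:approx}
\|M_N-A_{n(N)}(f)\|_\infty\lesssim\delta\qquad\text{for some }f\in\mathcal F.
\end{equation}

Let $L=2L_0+3$, where $L_0$ is the largest degree in $\mathcal F$. Take $f,f'\in\mathcal F$ and $n$ large, and expand $A_n(f)-A_{n-1}(f')$ over the triples of generation $n$. By \eqref{e:ell}, the coefficient of $T$ vanishes if $\ell(T)\le4$ or $\ell(T)>L$. Thus
\begin{equation}\label{e:onestep}
\big|\tau\big((A_n(f)-A_{n-1}(f'))c\big)\big|\lesssim_\delta V_n(c).
\end{equation}
Fix $f_0\in\mathcal F$ and a large $n_0$. Take finitely many $n_r>n_0$, $f_r\in\mathcal F$, unimodular scalars $\zeta_r$, and $q_r\ge0$ with $\sum q_r\le1$. Write
\[
A_{n_r}(f_r)-A_{n_0}(f_0)=\big(A_{n_r}(f_r)-A_{n_r-1}(f_0)\big)+\sum_{n_0<n<n_r}\big(A_n(f_0)-A_{n-1}(f_0)\big).
\]
For $n>n_0$ define
\[
c_n^f=\sum_{r:\,n_r=n,\,f_r=f}\zeta_rq_r,\qquad c_n=\sum_{r:\,n_r>n}\zeta_rq_r,
\]
and let these be $0$ for $n\le n_0$. They are sequences of contractions, and each has variation at most $2$ in $L^1(\M)$. By \eqref{e:onestep},
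\[
\Big|\sum_r\zeta_r\tau\big((A_{n_r}(f_r)-A_{n_0}(f_0))q_r\big)\Big|\lesssim_\delta\sum_{f\in\mathcal F}\sum_nV_n(c_n^f)+\sum_nV_n(c_n)\lesssim_\delta\gamma(n_0).
\]
With \eqref{e:approx} this gives $[\{M_N-A_{n_0}(f_0):n(N)>n_0\}]\le C\delta+C_\delta\gamma(n_0)$. By \eqref{e:tail}, and since $\delta$ is arbitrary, $(M_N)$ satisfies the hypothesis of Lemma \ref{l:bau}.

(2) Write $M_N(a,b)$ for the averages in question, and first let $a,b\in\M$. The crossed product $\M\rtimes\Z^2$ has a normal faithful tracial state that extends $\tau$. It contains commuting unitaries $v,w$ that implement $\alpha,\beta$, and
\[
\alpha^m(a)\beta^m(b)=v^m\,a\,(v^{-1}w)^m\,b\,w^{-m}.
\]
By the proof of (1), the hypothesis of Lemma \ref{l:bau} holds in the crossed product. It then holds in $\M$, where the supremum defining $[X]$ is over fewer $q_r$.

For $a,b\in L^2(\M)$, convergence in $L^1(\M)$ follows by density. For b.a.u.\ convergence we use Yeadon's theorem \cite{Ye}: if $x\in L^1(\M)_+$ and $\eps>0$, there is a projection $e$ with $\tau(e^\perp)<\eps$ and $\sup_N\|e\frac1N\sum_{m<N}\alpha^m(x)e\|_\infty<\infty$. Choose $a_k,b_k\in\M$ within $4^{-k}$ of $a,b$ in $L^2(\M)$. Apply the theorem, for $\alpha$ and $\beta$ respectively, to
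\[
aa^*+\sum_{k\ge1}4^k(a-a_k)(a-a_k)^*,\qquad b^*b+\sum_{k\ge1}4^k(b-b_k)^*(b-b_k),
\]
and let $e$ be the infimum of the two projections. By the Cauchy--Schwarz inequality, $\|e(M_N(a,b)-M_N(a_k,b_k))e\|_\infty\le C2^{-k}$ with $C$ independent of $N$ and $k$. It remains to intersect $e$ with projections, having complements of trace at most $2^{-k}\eps$, that witness the b.a.u.\ convergence of $M_N(a_k,b_k)$.
\end{proof}

\section{Maximality of the degree of linearity}\label{s:max}

The trilinear version of Theorem \ref{thm:erg} is false by \cite{AET}. So is that of Theorem \ref{thm:main}, by a matrix form of the chirp example of Muscalu, Tao and Thiele \cite{MTT}. We define $\Lambda_m$ for symbols of $n$ variables in the same way as for three.

\begin{prop}
Let $n\ge4$ and $\sum_{j=1}^n1/p_j=1$. The indicator $m$ of the set $\{x\in\J_N^n:x_1>x_3,\ x_2>x_4\}$ is monotone, and for large $N$ the norm of $\Lambda_m$ on $S^{p_1}\times\dots\times S^{p_n}$ is $\gtrsim\log N$.
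\end{prop}

\begin{proof}
Use the coordinate projections of $\mathbb C^N$. Let $\omega=e^{2\pi i/N}$ and $U=(N^{-1/2}\omega^{xy})_{x,y}$. Take $a_1=a_3=U$, $a_2=a_4=U^*$ and $a_j=1$ for $j>4$. The product of the norms is $N$. The phase of a term is $\omega^{(x_1-x_3)(x_2-x_4)}$, so
\[
\operatorname{Im}\Lambda_m=\operatorname{Im}\sum_{k,l=1}^{N-1}\Big(1-\frac kN\Big)\Big(1-\frac lN\Big)\omega^{kl}=\frac12\sum_{k=1}^{N-1}\Big(1-\frac kN\Big)\cot\frac{\pi k}N\gtrsim N\log N.\qedhere
\]
\end{proof}

\appendix
\section{From Schur multipliers to Fourier multipliers}

Transference of this kind is known, see \cite{NR} and, for continuous multilinear symbols, \cite{CKV}. Our symbols are discontinuous, so we include a proof.

\begin{prop}\label{p:transfer}
Assume \eqref{e:range} and let $D\subset\R^2$ be measurable. Suppose that for all $N$, $\delta>0$ and $\zeta\in\R^2$ the symbol
\[
m(x)=1_D\big(\zeta_1+\delta(x_1-x_2),\,\zeta_2+\delta(x_2-x_3)\big)
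\]
satisfies $|\Lambda_m(a_1,a_2,a_3)|\le C\prod\|a_j\|_{p_j}$ in $M_N(\M)$ with the coordinate projections. Then $T_D$ has norm at most $C$ between the spaces of Corollary \ref{cor:fourier}.
\end{prop}

\begin{proof}
By density and duality it suffices to take $\widehat f_j\in C_c^\infty(\R)\otimes\calS$ and to bound $\int\Theta$, where
\[
\Theta(\xi)=1_D(\xi)\,\tau\big(\widehat f_1(\xi_1)\widehat f_2(\xi_2)\widehat f_3(-\xi_1-\xi_2)\big).
\]
Put $\zeta_3=-\zeta_1-\zeta_2$. The periodic function
\[
F_j(\theta)=\sum_{n\in\Z}f_j\big((\theta+n)/\delta\big)e^{-2\pi i\zeta_j(\theta+n)/\delta}
\]
has Fourier coefficients $\delta\widehat f_j(\zeta_j+\delta k)$. As $f_j$ decays rapidly, $\|F_j\|_{p_j}\le\delta^{1/p_j}(\|f_j\|_{p_j}+o(1))$ when $\delta\to0$, uniformly in $\zeta$.

The Toeplitz matrix $a_j=(\widehat F_j(x-y))_{x,y\in\J_N}$ satisfies $\|a_j\|_p\le N^{1/p}\|F_j\|_p$. For $p=\infty$ this holds because $a_j$ is a compression of multiplication by $F_j$, for $p=2$ it follows from Parseval's identity, and for $2<p<\infty$ by interpolation. Divide the hypothesis by $N$ and let $N\to\infty$ to get
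\[
\delta^3\Big|\sum_{k\in\Z^2}\Theta(\zeta+\delta k)\Big|\le C\delta\prod_{j=1}^3\big(\|f_j\|_{p_j}+o(1)\big).
\]
Average over $\zeta\in[0,\delta)^2$, divide by $\delta$, and let $\delta\to0$.
\end{proof}

\end{document}
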